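\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=25mm,right=25mm,top=22mm,bottom=23mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
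\title[Flatness of reflectionless Riesz measures]{Flatness of reflectionless Riesz measures in codimension one and on Lipschitz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonzero reflectionless measure with polynomial growth for the $n$-dimensional Riesz transform in $\R^{n+1}$ is a multiple of Hausdorff measure on a hyperplane. This answers a question of Jaye--Nazarov and Tolsa in codimension one. In arbitrary codimension we obtain flatness under any one of three assumptions: some nonzero blow-down lies in an $(n+1)$-plane; the support contains a closed Lipschitz $n$-manifold of positive measure; or the singular set is $\cH^{n-1}$-null. No energy bound, Ahlfors regularity or $L^2$ bound is assumed. The general case in higher codimension remains open.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix integers $1\le n<d$, write $m=d-n$, and let $K_n(x)=x/|x|^{n+1}$ be the Riesz kernel in $\R^d$. We consider positive Radon measures with polynomial growth,
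\begin{equation}\label{eq:growth}
 \mu(B(x,r))\le Ar^n\qquad(x\in\R^d,\ r>0).
\end{equation}
Such a measure is \emph{reflectionless} if its Riesz transform is constant on its support, in the weak sense recalled in Definition~\ref{def:refl}. The basic examples are the \emph{flat} measures $\theta\cH^n|_L$, with $\theta>0$ and $L$ an affine $n$-plane. Jaye and Nazarov \cite[Question~1.2(b)]{JN2} asked the following question for AD-regular measures, and Tolsa \cite[Question~4.10]{Tolsa} asked it under \eqref{eq:growth}.

\medskip
\noindent\textbf{Problem.} Is every nonzero reflectionless measure flat?
\medskip

According to \cite{Tolsa}, the answer was known only for $n=1$, and was unknown even for AD-regular measures in codimension one. Chen, Liu and Liu \cite{CLL} then proved rigidity under assumptions at infinity. Their main theorem says that a reflectionless measure is supported in a translate of an $n$-dimensional subspace $P$ if $\mu(B(0,R))\ge cR^n$ for large $R$ and the orthogonal energy
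\[
 \mathcal E_P(R)=\iint_{B(0,R)\times B(0,R)}
 \frac{|\Pi_{P^\perp}(x-y)|^2}{|x-y|^{n+1}}\,d\mu(x)d\mu(y)
\]
is bounded in $R$. They deduce flatness for finite-energy Lipschitz graphs whose density differs from a constant by an $L^2$ function, and for compact perturbations of a flat measure.

\subsection{Rigidity in codimension one}
For $d=n+1$ no additional assumption is needed.

\begin{theorem}\label{thm:one}
Let $d=n+1$. Every nonzero reflectionless measure on $\R^d$ is flat.
\end{theorem}

The definitions in \cite{CLL,Tolsa} also require the Riesz transform to be bounded on $L^2(\mu)$. None of our proofs uses that requirement.

\subsection{Rigidity under an assumption at infinity}
Put $\mu_{x,r}(S)=r^{-n}\mu(x+rS)$. A \emph{blow-down} of $\mu$ is a vague limit of $\mu_{x,R_k}$ with $R_k\to\infty$; the choice of $x$ is immaterial.

\begin{theorem}\label{thm:infinity}
Let $1\le n<d$ and let $\mu$ be reflectionless. If some nonzero blow-down of $\mu$ is supported in an affine $(n+1)$-plane, then $\mu$ is flat. In particular, $\mu$ is flat if, for some $(n+1)$-dimensional subspace $P$,
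\begin{equation}\label{eq:energy}
 \limsup_{R\to\infty}R^{-n}\mu(B(0,R))>0
 \quad\text{and}\quad \mathcal E_P(R)=o(R^{n+1}).
\end{equation}
\end{theorem}

This contains the three rigidity theorems \cite[Theorems~1.1--1.3]{CLL}. Note that $\mathcal E_P(R)=O(R^{n+1})$ for every measure satisfying \eqref{eq:growth}.

\subsection{Two classes of measures in arbitrary codimension}
The next theorem assumes nothing at infinity. A point $x\in\supp\mu$ is \emph{regular} if $\mu_{x,r_k}$ converges to a flat measure along some sequence $r_k\to0$. Write $\Reg\mu$ for the set of regular points and $\Sing\mu=\supp\mu\setminus\Reg\mu$. A \emph{closed Lipschitz $n$-manifold} is a closed subset of $\R^d$ which is locally bi-Lipschitz equivalent to open subsets of $\R^n$.

\begin{theorem}\label{thm:manifold}
Let $1\le n<d$ and let $\mu\ne0$ be reflectionless. Then $\mu$ is flat if either
\begin{enumerate}
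\item[(a)] $\supp\mu$ contains a closed Lipschitz $n$-manifold $\Sigma$ with $\mu(\Sigma)>0$, or
\item[(b)] $\cH^{n-1}(\Sing\mu)=0$.
\end{enumerate}
\end{theorem}

For example, a reflectionless measure whose support is an entire Lipschitz graph is flat, whatever the slope, the energy and the density.

Theorem~\ref{thm:manifold} falls short of a full solution for $2\le n\le d-2$. Its proof needs an $n$-cycle in the support on which the potential is constant. We cannot produce such a cycle when the singular set is large, even for AD-regular measures.

\subsection{Relation to previous work and organization}
The general theory is due to Jaye and Nazarov \cite{JN1,JN2}. Lemma~\ref{lem:collapse} is a version of their collapse lemma. They showed that flatness of the AD-regular reflectionless measures implies the David--Semmes conjecture. That conjecture was proved in codimension one by Nazarov, Tolsa and Volberg \cite{NTV}, and a proof in the remaining codimensions is given in the recent preprint \cite{OAI}. These works establish uniform rectifiability rather than flatness. Our Lemma~\ref{lem:height} follows the scheme used in \cite{OAI} for AD-regular measures: normalized heights, a fractional energy estimate, and an affine limit. Without lower regularity the density could vanish along the iteration, and we exclude this by a quadratic estimate (Lemma~\ref{lem:density}).

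In codimension one the potential of $\mu$ is a stationary harmonic function; see \cite{Rodiac} for the planar case and \cite{CW} for regularity under the additional equation $u\Delta u=0$. We blow up where the gradient is nearly maximal, a device familiar from Alt and Caffarelli \cite{AC}. Touching the support by a ball goes back to Vihtil\"a \cite{Vih}.

In higher codimension we have no maximum principle for the gradient. We use instead that the potential is $(n+1)$-plurisubharmonic (see \cite{HL}), which restricts the index of critical points as in the Andreotti--Frankel theorem. The resulting Morse argument plays the role that the Alt--Caffarelli--Friedman formula \cite{ACF} plays for two-sided hypersurfaces.

Section~\ref{sec:prelim} introduces the potential, and Section~\ref{sec:reg} proves an $\eps$-regularity theorem. Theorems~\ref{thm:one} and~\ref{thm:infinity} are proved in Section~\ref{sec:one}, and Theorem~\ref{thm:manifold} in Section~\ref{sec:morse}.

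\section{Preliminaries}\label{sec:prelim}
In this section we extend the Riesz field to a half-space of one more dimension and fix its additive constant. We then show that the field is bounded, describe its weak limits, and classify the measures carried by an $n$-plane.

\subsection{The weak identity and the extended field}
\begin{definition}[\cite{JN1}]\label{def:refl}
A measure $\mu$ satisfying \eqref{eq:growth} is reflectionless if
\begin{equation}\label{eq:def}
 \lim_{k\to\infty}\frac12\iint K_n(x-y)\bigl(f(y)\chi_k(x)-f(x)\chi_k(y)\bigr)\,d\mu(x)d\mu(y)=0
\end{equation}
for every $f\in\Lip_c(\R^d)$ with $\int f\,d\mu=0$. Here $\chi_k\in\Lip_c(\R^d)$, $0\le\chi_k\le1$, and $\chi_k=1$ on $B(0,k)$.
\end{definition}

Multiplying $\mu$ by a constant, we take $A=1$. Let $\cM$ be the class of nonzero reflectionless measures with $A=1$. We write $\Gamma=\supp\mu$, $B_r=B(0,r)$ and $N=n+1$. Constants depend on $n$, $d$ and the indicated parameters. We often use the bounds
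\[
 \int_{|x-y|<r}|x-y|^{1-n}\,d\mu(y)\le Cr,\qquad
 \int_{|x-y|\ge r}|x-y|^{-N}\,d\mu(y)\le C/r.
\]

Let $\HH=\R^d\times(0,\infty)$, with points $z=(x,t)$, and identify $\R^d$ with $\partial\HH$. Put
\[
 p_t(h)=\kappa(|h|^2+t^2)^{-N/2},\qquad w_t=p_0-p_t,
\]
where $\kappa$ is chosen so that $tp_t$ is the Poisson kernel of $\R^n$. Then
$0\le w_t(h)\le C\min\{|h|^{-N},t^2|h|^{-N-2}\}$. Given $b\in\R^d$, define on $\overline\HH\setminus\Gamma$
\[
 F(x,t)=b+\int\bigl[(x-y)p_t(x-y)+yp_1(y)\bigr]d\mu(y),\qquad
 \Theta(x,t)=t\int p_t(x-y)\,d\mu(y).
\]
The field $G=(F,\Theta)$ is the gradient of a function $u$ on $\HH$, the \emph{potential}, and
\[
 \nabla^2u(z)=\kappa\int\Bigl(I-N\frac{(z-y)\otimes(z-y)}{|z-y|^2}\Bigr)\frac{d\mu(y)}{|z-y|^N}.
\]
Consequently
\begin{equation}\label{eq:grad}
 ct^{-n}\mu(B(x,t))\le\Theta(z)\le C,\qquad
 |\nabla G(z)|\le C\min\{\Theta(z)/t,\ 1/\dist(z,\Gamma)\}.
\end{equation}
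For every $(n+1)$-dimensional subspace $E\subset\R^{d+1}$, the trace of the Hessian on $E$ is
\begin{equation}\label{eq:trace}
 \tr_E\nabla^2u(z)=\kappa N\int\frac{\dist(y,z+E)^2}{|z-y|^{n+3}}\,d\mu(y)\ge0.
\end{equation}

\begin{lemma}\label{lem:normalize}
For $\mu\in\cM$ there is exactly one $b$ such that, for all $f\in\Lip_c(\R^d)$ and $t>0$,
\begin{equation}\label{eq:weak}
 \int fF(\cdot,t)\,d\mu=-\frac12\iint(f(x)-f(y))(x-y)w_t(x-y)\,d\mu(x)d\mu(y).
\end{equation}
In particular,
\begin{equation}\label{eq:Ot}
 \Bigl|\int fF(\cdot,t)\,d\mu\Bigr|\le Ct\Lip(f)\,\mu(\{f\ne0\}).
\end{equation}
Conversely, suppose that $\mu\ne0$ satisfies \eqref{eq:growth} with $A=1$ and that, for some $b$, $\int fF(\cdot,t)\,d\mu\to0$ as $t\to0$ for all such $f$. Then $\mu\in\cM$, and \eqref{eq:weak} holds with this $b$.
\end{lemma}

\begin{proof}
Since $\int|x-y|^2w_t(x-y)\,d\mu(y)\le Ct$, the right side of \eqref{eq:weak} is bounded as in \eqref{eq:Ot}. Let $\ell(f)$ be the left side minus the right side. Symmetrizing the identity
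\[
 F(x,s)-F(x,t)=\int(x-y)(w_t-w_s)(x-y)\,d\mu(y)
\]
shows that $\ell(f)$ does not depend on $t$.

Suppose that $\int f\,d\mu=0$, and insert $\kappa K_n(h)=hw_t(h)+hp_t(h)$ in \eqref{eq:def}. By dominated convergence the first part gives the right side of \eqref{eq:weak}. The second part gives $-\int fF(\cdot,t)\,d\mu$, by Fubini's theorem after subtracting $xp_1(x)$ from the kernel. So the limit in \eqref{eq:def} is $-\ell(f)/\kappa$. Thus $\mu$ is reflectionless exactly when $\ell(f)=b'\int f\,d\mu$ for some vector $b'$, and $b'$ can be absorbed in $b$. Both assertions follow.
\end{proof}

From now on $b$ has this value. The class $\cM$ is invariant under rotations and under $\mu\mapsto\mu_{x,r}$, and the field of $\mu_{x,r}$ is $(y,t)\mapsto G(x+ry,rt)$. For a flat measure, up to an additive constant,
\begin{equation}\label{eq:flat}
 \mu=\theta\cH^n|_L,\qquad u(x,t)=\theta\bigl(\dist(x,L)^2+t^2\bigr)^{1/2}.
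\end{equation}

\subsection{Bounds and weak limits}
\begin{lemma}\label{lem:collapse}
Let $\mu\in\cM$. Then $|F(x,t)|\le C\Theta(x,t)^{1/n}$ for $x\in\Gamma$ and $t>0$. Moreover $|G|\le C$ on $\overline\HH\setminus\Gamma$, so $u$ extends to a Lipschitz function on $\overline\HH$.
\end{lemma}

\begin{proof}
For $\mu$-almost every $x$ we have $\liminf_{r\to0}r^{-d}\mu(B(x,r))>0$, and by continuity it suffices to treat such $x$. Rescale to $x=0$, $t=1$, and put $\vartheta=\Theta(0,1)$. There is a largest $r=2^{-j}\le1$ with $\mu(B_{2r})\le2^{d+1}\mu(B_r)$. By maximality, $\mu(B_\rho)\le C\rho^{d+1}\vartheta$ for $r\le\rho\le1$. Hence $\Theta(0,\rho)\le C\rho\vartheta$ in this range. By \eqref{eq:grad},
\[
 \Theta(y,r)\le C\vartheta,\qquad |F(y,r)-F(0,1)|\le C\vartheta\qquad(y\in B_{2r}).
\]
For $y\in B_{2r}$ and $0<\tau\le1$, splitting at $|y-y'|=\tau r$ gives
\[
 r^{-1}\int|y-y'|^2w_r(y-y')\,d\mu(y')\le C\tau+C\tau^{1-n}\vartheta .
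\]
Apply \eqref{eq:weak} with $t=r$, $\mathbf 1_{B_r}\le f\le\mathbf 1_{B_{2r}}$ and $\Lip(f)\le1/r$. The doubling property of $r$ yields $|F(0,1)|\le C(\tau+\tau^{1-n}\vartheta)$. Take $\tau=\min\{1,\vartheta^{1/n}\}$.

For general $z$, let $y\in\Gamma$ be a nearest point and $\rho=|z-y|$. Join $z$ to $(y,\rho)$ by a vertical and then a horizontal segment. This path has length at most $2\rho$ and stays at distance at least $\rho$ from $\Gamma$. Now use \eqref{eq:grad}.
\end{proof}

\begin{lemma}\label{lem:compact}
Every sequence $\mu_k\in\cM$ has a subsequence such that $\mu_k\to\mu$ vaguely and $G_k\to G$ in $C^\infty_{\rm loc}(\HH)$. Either $\mu\in\cM$ and $G$ is its field, or $\mu=0$ and $G=(b,0)$ is constant. Furthermore:
\begin{enumerate}
\item[(i)] if $z_k\to z$ in $\overline\HH$ and $\inf_k\dist(z_k,\Gamma_k)>0$, then $G_k(z_k)\to G(z)$;
\item[(ii)] if $x_k\in\Gamma_k$ and $x_k\to x\notin\Gamma$, then $F(x,0)=0$.
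\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $b_k=F_k(0,1)$ are bounded, and the integrands defining $G_k$ are $O(|y|^{-N})$ at infinity. This gives the convergence, and (i) follows from \eqref{eq:grad}. By \eqref{eq:Ot}, the limit satisfies $\int fF(\cdot,t)\,d\mu=O(t)$, so Lemma~\ref{lem:normalize} applies. In (ii), Lemma~\ref{lem:collapse} gives $|F(x,t)|\le C\Theta(x,t)^{1/n}$, and $\Theta(x,t)\to0$ as $t\to0$.
\end{proof}

Convergence of measures will always include this convergence of fields.

\subsection{Measures on a plane}
\begin{lemma}\label{lem:planar}
If $\mu\in\cM$ is supported in an $n$-plane, then $\mu$ is flat.
\end{lemma}

\begin{proof}
Assume that the plane is a subspace $P$, and fix a unit vector $v\in P$. By \eqref{eq:trace}, the even extension of $v\cdot F$ is harmonic in $(P\times\R)\setminus\Gamma$. Suppose that its supremum $M$ is positive. Take $z_k\in P\times(0,\infty)$ with $v\cdot F(z_k)\to M$, let $y_k\in\Gamma$ be nearest to $z_k$, and pass to a limit $\mu'$ of $\mu_{y_k,|z_k-y_k|}$. Then $v\cdot F'$ attains the value $M$ away from $\Gamma'$. By the strong maximum principle, $v\cdot F'\equiv M$ on $P\times(0,\infty)$. This contradicts \eqref{eq:Ot} if $\mu'\ne0$, and Lemma~\ref{lem:compact}(ii) at the origin if $\mu'=0$.

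Applying this to $\pm v$, we see that the harmonic function $u|_{P\times(0,\infty)}$ depends only on $t$. Hence $\Theta=\partial_tu$, the Poisson extension of $\mu$, is constant there.
\end{proof}

\section{Excess decay and regular points}\label{sec:reg}
This section shows that closeness to a flat measure at one scale improves at all smaller scales. Two estimates are needed. The first improves the height of the support while the density stays positive, and the second bounds the change of density by a power of the height.

\subsection{The excess}
For an affine $n$-plane $L$ put
\[
 e(x,r,L)^2=\sup_{R\ge r}\Bigl(\frac rR\Bigr)^{1/2}R^{-n-2}\int_{B(x,R)}\dist(y,L)^2\,d\mu(y),
 \qquad e(x,r)=\inf_Le(x,r,L).
\]
Directly from the definition, for $\Lambda\ge1$,
\begin{equation}\label{eq:move}
 e(x',r',L)\le C\Lambda^{n+3}e(x,r,L)
 \quad\text{if }|x'-x|\le\Lambda r,\quad r/\Lambda\le r'\le\Lambda r.
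\end{equation}
Summing over dyadic annuli gives, for $z=(x,t)$,
\begin{equation}\label{eq:tails}
 \int\frac{\dist(y,L)^j}{|z-y|^{n+3}}\,d\mu(y)\le Ct^{j-3}e(x,t,L)^j\qquad(j=1,2).
\end{equation}
We call $(x,r)$ \emph{$a$-dense} if $x\in\Gamma$ and $\Theta(x,r)\ge a$. For $x\in\Gamma$ define
\[
 \omega(x,r)=\sup\bigl\{|G(y,t)-(0,\Theta(x,r))|:\ y\in\Gamma,\ |y-x|\le r,\ r/2\le t\le2r\bigr\}.
\]

\begin{lemma}\label{lem:soft}
Let $\mu_k,\mu\in\cM$ and $a,\eta>0$.
\begin{enumerate}
\item[(i)] If $\mu_k\to\theta\cH^n|_L$ with $\theta>0$, then $\Gamma_k\to L$ locally in Hausdorff distance, and $e_k(x,r,L)\to0$ locally uniformly in $\HH$.
\item[(ii)] If $(0,1)$ is $a$-dense for $\mu_k$ and $e_k(0,1,L_k)\to0$, then along a subsequence $L_k\to P\ni0$ and $\mu_k\to\theta\cH^n|_P$ with $\theta\ge a$.
\item[(iii)] If $(x,r)$ is $a$-dense and $e(x,r,L)\le\eps(a,\eta)$, then $\omega(x,r)\le\eta$. Moreover $\Gamma\cap B(x,2r)$ lies within $\eta r$ of $L$, and $L\cap B(x,2r)$ lies within $\eta r$ of $\Gamma$.
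\item[(iv)] If $(x,r)$ is $a$-dense and $e(x,r,L),e(x,r,L')\le\eps\le\eps(a)$, then
$\dist(y,L')\le C(a)\eps(r+|y-x|)$ for $y\in L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:flat}, a flat measure has $F(x,0)\ne0$ off its plane. So Lemma~\ref{lem:compact}(ii) gives the convergence of supports in (i). For the excess, the terms with $R\ge R_1$ are $O(R_1^{-1/2})$, and the others tend to zero uniformly.

In (ii), a limit measure has $\Theta(0,1)\ge a$, so it is nonzero. The planes $L_k$ therefore meet a fixed ball, and the limit is carried by their limit. Apply Lemma~\ref{lem:planar} and (i). Statement (iii) follows from (i), (ii) and \eqref{eq:flat} by contradiction.

For (iv), take $n+1$ balls of radius $cr$ centered at the vertices of a regular simplex of size comparable to $r$ in $L\cap B(x,r/2)$. By (ii), each has mass at least $c(a)r^n$. By Chebyshev's inequality, each contains a point within $C\eps r$ of both planes. These points are quantitatively affinely independent, which gives the claim.
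\end{proof}

\subsection{Decay of the height}
\begin{lemma}\label{lem:height}
For $a>0$ there are $\tau\in(0,1/2)$ and $\eps>0$ such that $e(x,\tau r)\le\tau^{1/8}e(x,r)$ whenever $\mu\in\cM$, $(x,r)$ is $a$-dense and $e(x,r)\le\eps$.
\end{lemma}

\begin{proof}
We fix $\tau=\tau(a)$ at the end. Suppose that the inequality fails at $(0,1)$ for measures $\mu_k$ with $\eps_k=e_k(0,1)\to0$. By \eqref{eq:move}, $\eps_k>0$. After rotations, $e_k(0,1,P+y_k)\le2\eps_k$ for a fixed subspace $P$. By Lemma~\ref{lem:soft} we may assume that $\mu_k\to\theta\cH^n|_P$, $\theta\ge a$. Fix a unit vector $v\perp P$ and put $\phi_k(y)=v\cdot(y-y_k)/\eps_k$. Then
\begin{equation}\label{eq:phi}
 \int_{B_R}\phi_k^2\,d\mu_k\le4R^{n+5/2}\qquad(R\ge1).
\end{equation}
Along a subsequence, $\phi_k\mu_k\to\phi\,\theta\cH^n|_P$ vaguely, and $\phi$ satisfies the corresponding bound.

Write $Df=f(x)-f(y)$ and $\mathcal B_k(f,g)=\frac12\iint Df\,Dg\,w_1(x-y)\,d\mu_kd\mu_k$. We have $v\cdot F_k(x,1)/\eps_k=c_k+g_k(x)$, where $c_k$ is a constant and
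\[
 g_k(x)=\phi_k(x)\Theta_k(x,1)-\int\phi_k(y)\bigl(p_1(x-y)-p_1(y)\bigr)\,d\mu_k(y).
\]
By \eqref{eq:phi}, $|g_k|\le C|\phi_k|+C_R$ on $B_R$. The identity \eqref{eq:weak} becomes
\begin{equation}\label{eq:heighteq}
 \int f(c_k+g_k)\,d\mu_k=-\mathcal B_k(\phi_k,f).
\end{equation}

\emph{Energy bound.} Let $\zeta\in\Lip_c$, with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Put
\[
 I_k=\iint(D\phi_k)^2(\zeta(x)+\zeta(y))^2w_1(x-y)\,d\mu_kd\mu_k<\infty.
\]
We use the two elementary inequalities
\begin{gather*}
 D\phi_k\,D(\zeta^2\phi_k)\ge\tfrac18(\zeta(x)+\zeta(y))^2(D\phi_k)^2
 -\tfrac12(\phi_k(x)+\phi_k(y))^2(D\zeta)^2,\\
 \int(D\zeta)^2w_1(x-y)\,d\mu_k(x)\le C_\zeta(1+|y|)^{-n-3}.
\end{gather*}
With \eqref{eq:phi} they give $\mathcal B_k(\phi_k,\zeta^2\phi_k)\ge I_k/16-C_\zeta$. Also $|\mathcal B_k(\phi_k,\zeta^2)|\le C_\zeta I_k^{1/2}$. Taking $f=\zeta^2$ and $f=\zeta^2\phi_k$ in \eqref{eq:heighteq}, we obtain for large $k$
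\[
 |c_k|\le C_{\zeta,a}(1+I_k^{1/2}),\qquad I_k\le C_\zeta(1+|c_k|).
\]
Thus $c_k$ and $I_k$ are bounded.

\emph{The limit is affine.} Let $f\in C_c^\infty(\R^d)$ with $\int_Pf=0$. The part of $\mathcal B_k(\phi_k,f)$ where $|x-y|<\delta$ is $O(\delta^{1/2})$, by the energy bound and Cauchy--Schwarz. The tails are uniformly small by \eqref{eq:phi}. We may therefore pass to the limit in \eqref{eq:heighteq}. Since $p_1+w_1=\kappa|h|^{-N}$, the result is
\[
 \int_P\phi\,(-\Delta)^{1/2}f=0.
\]
If $f$ is a Schwartz function on $P$ with mean zero, then $|(-\Delta)^{1/2}f(y)|$ is at most $(1+|y|)^{-n-2}$ times a Schwartz seminorm of $f$. So the identity extends to such $f$. It follows that $\widehat\phi$ is supported at the origin. By \eqref{eq:phi}, $\phi$ is affine, with coefficients bounded by $C(a)$.

\emph{Conclusion.} Let $\Pi$ be the projection onto $P$ and $\psi_k=\phi_k-\phi\circ\Pi$. Then $\psi_k\mu_k\to0$ vaguely, and $\psi_k$ has locally bounded energy. Tile $P$ by cubes $Q$ of small side $\delta$, and put $\widetilde Q=\{y:\Pi y\in Q,\ \dist(y,P)<\delta\}$. For large $k$, the sets $\widetilde Q$ meeting $B_1$ cover $\Gamma_k\cap B_1$ and have mass at least $a\delta^n/2$. The means $\bar\psi_{k,Q}$ of $\psi_k$ on them tend to zero, and
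\[
 \int_{\widetilde Q}|\psi_k-\bar\psi_{k,Q}|^2\,d\mu_k
 \le C(a)\delta\iint_{\widetilde Q\times\widetilde Q}\frac{(D\psi_k)^2}{|x-y|^N}\,d\mu_kd\mu_k .
\]
Summing and letting $\delta\to0$ shows that $\int_{B_1}\psi_k^2\,d\mu_k\to0$.

Do this for each $v$ in an orthonormal basis of $P^\perp$, and let $L_k'$ be the common zero set of the resulting functions $\psi_k$. In $e_k(0,\tau,L_k')^2$, the terms with $\tau\le R\le1$ are $o(\eps_k^2)$. Those with $R\ge1$ are at most $C(a)\tau^{1/2}\eps_k^2$. This is a contradiction if $C(a)\tau^{1/2}<\tau^{1/4}$.
\end{proof}

\subsection{Oscillation of the density}
\begin{lemma}\label{lem:density}
There is $\beta_0=\beta_0(n)\in(0,1)$ such that $\omega(x,r)\le C(a)\,e(x,r)^{\beta_0}$ whenever $\mu\in\cM$ and $(x,r)$ is $a$-dense.
\end{lemma}

\begin{proof}
Let $\Omega(\eps,a)$ be the supremum of $\omega(x,r)$ over all $\mu\in\cM$ and all $a$-dense $(x,r)$ with $e(x,r)<\eps$. By Lemma~\ref{lem:soft}, $\Omega(\eps,a)\to0$ as $\eps\to0$. Put $J=10n+61$. We claim that, for $a\ge a_0>0$, $\eps\le1$ and $\delta\le\delta(a_0)$,
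\begin{equation}\label{eq:quad}
 \Omega(\eps,a)\le\delta\quad\Longrightarrow\quad
 \Omega(\eps\delta^J,a+\delta^{1/2})\le\delta^{3/2}.
\end{equation}

This implies the lemma. Indeed, take $a_0=a/2$ and $\delta_j=\delta_0^{(3/2)^j}$, with $\delta_0\le\delta(a_0)$ so small that $\sum\delta_j^{1/2}\le a/2$. Choose $\eps_0\le1$ with $\Omega(\eps_0,a_0)\le\delta_0$. Iterating \eqref{eq:quad} gives $\Omega(\eps_0\delta_j^{2J},a)\le\delta_j$ for all $j$. So we may take $\beta_0=1/(3J)$.

To prove \eqref{eq:quad}, let $(0,1)$ be $(a+\delta^{1/2})$-dense, with $e(0,1,L)<\eps\delta^J$. Put $\theta=\Theta(0,1)$ and $\Lambda=\delta^{-10}$. Constants below depend on $a_0$. By \eqref{eq:move},
\begin{equation}\label{eq:tiny}
 e(x,t,L)<\eps\delta^{30}\qquad(|x|\le\Lambda,\ \Lambda^{-1}\le t\le\Lambda).
\end{equation}

\emph{Step 1: first-order bounds.} Let $y\in\Gamma\cap B_\Lambda$ and $\Lambda^{-1}\le t\le\Lambda$. Move from $(0,1)$ up to $(0,\Lambda)$, across to $(y,\Lambda)$, and down to $(y,t)$. This takes $O(\log(1/\delta))$ steps, each controlled by $\omega$ at the preceding point. While $\Theta\ge a$, each step changes $\Theta$ by at most $\delta$. Hence all these points are $a$-dense, and
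\begin{equation}\label{eq:first}
 |G(y,t)-(0,\theta)|\le C\eta,\qquad\eta=\delta\log(1/\delta).
\end{equation}
Apply Lemma~\ref{lem:soft}(iii) at $(y,h)$, where $h=\delta^{10}$. It shows that $\Gamma\cap B_\Lambda$ lies within $h/10$ of $L$. It also shows that $\dist(\cdot,\Gamma)$ takes no value in $(h/10,h)$ on $L\cap B_{\Lambda/2}$. By connectedness, $L\cap B_{\Lambda/2}$ lies within $h/10$ of $\Gamma$. By \eqref{eq:grad}, the bound \eqref{eq:first} therefore also holds for $y\in L\cap B_{\Lambda/2}$ and $\delta^8\le t\le\Lambda$.

\emph{Step 2: averages of $F$ are of second order.} Put $\sigma=\delta^2$, $s=\delta^4$ and $s'=\delta^8$. Let $\zeta\ge0$ be a smooth radial function supported in $B_1$, with integral one over $n$-planes through the origin. For $q\in L$ with $|q|\le2\delta^{-2}$, set
\[
 f_q(x)=\sigma^{-n}\zeta((x-q)/\sigma),\qquad
 \widetilde F(q,t)=\int_Lf_qF(\cdot,t)\,d\cH^n,\qquad g=f_qF(\cdot,s).
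\]
By \eqref{eq:Ot}, $|\int g\,d\mu|\le Cs/\sigma=C\delta^2$.

We compare this integral with $\int_Lg\,\Theta(\cdot,s')\,d\cH^n$. In the latter, a point $y\in\Gamma$ contributes $s'/s_y$ times the Poisson extension of $g|_L$ at height $s_y=(s'^2+\dist(y,L)^2)^{1/2}$ above the projection of $y$. We have $|g|\le C\sigma^{-n}$ and $\Lip(g)\le C\sigma^{-n}/s$. For $y\in B(q,2\sigma)$, the contribution thus differs from $g(y)$ by at most
\[
 C\sigma^{-n}\bigl((s'/s)^{1/2}+h/s'+h/s\bigr)\le C\sigma^{-n}\delta^2.
\]
The remaining points have $g(y)=0$ and contribute at most $Cs'/\sigma$ in total. Hence $|\int_Lg\,\Theta(\cdot,s')\,d\cH^n|\le C\delta^2$. By Step 1,
\begin{equation}\label{eq:second}
 \theta|\widetilde F(q,s)|\le\int_Lf_q|F(\cdot,s)|\,|\Theta(\cdot,s')-\theta|\,d\cH^n+C\delta^2\le C\eta^2.
\end{equation}

\emph{Step 3: return to height one.} Let $\Delta'$ be the Laplacian of $L\times\R$. By \eqref{eq:trace}, its gradient in $z$, and \eqref{eq:tails},
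\[
 t|\Delta'u|+t^2|\Delta'G|\le Ce(x,t,L)\qquad(x\in L).
\]
By \eqref{eq:tiny}, $|\Delta'\widetilde F|\le C\delta^{22}$ in the cylinder $\{q\in L,\ |q|<\delta^{-2},\ s<t<\delta^{-2}\}$. The function $\widetilde F$ is bounded by $C$, and satisfies \eqref{eq:second} on the bottom. Seen from points with $|q|,t\le4$, the rest of the boundary has harmonic measure $O(\delta^2)$. So $|\widetilde F|\le C\eta^2$ at these points.

Since $|F-\widetilde F|\le C\sigma$ for $t\ge1/8$, we get $|F(x,t)|\le C\eta^2$ for $x\in L\cap B_4$ and $1/8\le t\le4$. By interior estimates, the derivatives of $F$ along $L\times\R$ obey the same bound for $x\in L\cap B_3$ and $1/4\le t\le3$. So do those of $\Theta$, because
\[
 \partial_v\Theta=v\cdot\partial_tF\quad(v\text{ parallel to }L),\qquad
 \partial_t\Theta=\Delta'u-\dv_LF.
\]
Finally, $\Gamma\cap B_2$ lies within $h$ of $L$. Thus $\omega(0,1)\le C\eta^2\le\delta^{3/2}$.
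\end{proof}

\subsection{Regular points}
Put $\beta=\beta_0/8$.

\begin{proposition}\label{prop:reg}
For $a>0$ there are $\eps_a\in(0,1)$ and $C=C(a)$ with the following property. Let $\mu\in\cM$, let $(x,r)$ be $a$-dense, and let $\eps=e(x,r)\le\eps_a$. Then every $y\in\Gamma\cap\overline B(x,r)$ is regular, and $\mu_{y,t}$ converges as $t\to0$ to a flat measure $\theta(y)\cH^n|_{P_y}$. For $0<t\le r$,
\begin{gather}
 e(y,t,y+P_y)\le C\eps(t/r)^{1/8},\label{eq:edecay}\\
 \omega(y,t)+|\Theta(y,t)-\theta(y)|\le C(\eps t/r)^\beta,\qquad
 |\theta(y)-\Theta(x,r)|\le C\eps^\beta.\label{eq:tdecay}
\end{gather}
Both $\theta(y)$ and $P_y$ are continuous in $y$. In $B(x,r/10)$, the set $\Gamma$ coincides with a $\frac1{50}$-Lipschitz graph over $x+P_x$.
\end{proposition}

\begin{proof}
If $\eps=0$, then $\mu$ is flat by Lemma~\ref{lem:soft}(ii); so assume $\eps>0$. For $\eps_a$ small, Lemma~\ref{lem:density} and \eqref{eq:move} give $\Theta(y,r)\ge3a/4$ and $e(y,r)\le C\eps$. Let $(t_1,r]$ be the largest interval on which $\Theta(y,\cdot)\ge a/2$. Iterating Lemma~\ref{lem:height} and then applying Lemma~\ref{lem:density}, we obtain on this interval
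\[
 e(y,t)\le C\eps(t/r)^{1/8},\qquad\omega(y,t)\le C(\eps t/r)^\beta.
\]
Summing over dyadic scales gives $|\Theta(y,t)-\Theta(y,r)|\le C\eps^\beta\le a/8$. Hence $t_1=0$, and \eqref{eq:tdecay} follows with $\theta(y)=\lim_{t\to0}\Theta(y,t)$.

By Lemma~\ref{lem:soft}(iv), nearly optimal planes at the scales $2^{-j}r$ converge geometrically. Their limit $y+P_y$ satisfies \eqref{eq:edecay}. Lemma~\ref{lem:soft}(ii) now gives the convergence of $\mu_{y,t}$. The function $\theta$ is a uniform limit of continuous functions. Comparing planes at the scale $|y-y'|$ shows that $P_y$ is H\"older continuous and within $C\eps$ of $P_x$.

In particular $e(y,t,y+P_x)\le C\eps$ for $t\le r$. By Lemma~\ref{lem:soft}(iii), within $B(y,2t)$ each of $\Gamma$ and $y+P_x$ lies within $t/100$ of the other. Taking $t=|y-y'|$ shows that $\Gamma\cap B(x,r/2)$ is contained in a $\frac1{50}$-Lipschitz graph. To see that the graph is filled, let $\Pi$ be the projection onto $x+P_x$, and let $q\in(x+P_x)\cap B(x,r/10)$. Choose $y\in\Gamma\cap\overline B(x,r/3)$ minimizing $t=|\Pi y-q|$. Then $t<r/10$ and $|y-x|<0.21r$. If $t>0$, some point of $\Gamma$ lies within $t/100$ of $y+q-\Pi y$, contradicting minimality.
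\end{proof}

By Lemma~\ref{lem:soft}(i), the proposition applies at every regular point, for some $a$ and $r$. Thus $\Reg\mu$ is open in $\Gamma$ and is a Lipschitz $n$-manifold.

\begin{corollary}\label{cor:down}
Let $\mu\in\cM$ and $x\in\Gamma$. If $(x,R_k)$ is $a$-dense and $e(x,R_k)\le\eps_a$ for some $R_k\to\infty$, then $\mu$ is flat. In particular, $\mu$ is flat if it has a flat blow-down.
\end{corollary}

\begin{proof}
By \eqref{eq:edecay}, $e(x,1,x+P_x)\le CR_k^{-1/8}\to0$. Apply Lemma~\ref{lem:planar}. The last assertion follows from Lemma~\ref{lem:soft}(i).
\end{proof}

\begin{lemma}\label{lem:pick}
Let $\mu\in\cM$ be non-flat, and let $y_k\in\Reg\mu$ satisfy $\theta(y_k)\to\theta_*>0$. Put $a=\theta_*/2$. Along a subsequence there are $r_k>0$ such that $(y_k,r_k)$ is $a$-dense, $e(y_k,r_k)\le\eps_a$, and $\mu_{y_k,r_k}$ converges to a non-flat $\mu'\in\cM$. The origin is a regular point of $\mu'$, with density $\theta_*$.
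\end{lemma}

\begin{proof}
Let $2r_k$ be the supremum of those $R$ such that, for all $r\le R$, the pair $(y_k,r)$ is $a$-dense and $e(y_k,r)\le\eps_a$. It is positive for large $k$, and finite by Corollary~\ref{cor:down}. The estimates \eqref{eq:edecay} and \eqref{eq:tdecay} pass to a limit $\mu'$, giving $e'(0,t)\le Ct^{1/8}$ and $|\Theta'(0,t)-\theta_*|\le Ct^\beta$. So $0\in\Reg\mu'$, with density $\theta_*$. If $\mu'$ were flat, Lemma~\ref{lem:soft}(i) would give the two defining conditions for all $r\in[r_k,4r_k]$ and large $k$. This contradicts the choice of $r_k$.
\end{proof}

\section{Proof of Theorems~\ref{thm:one} and~\ref{thm:infinity}: a maximum principle for the field}\label{sec:one}
Until the last proof of this section, $d=n+1$ and we write $F(x)=F(x,0)$. This field is the gradient of a harmonic function on $\R^d\setminus\Gamma$. We show that $|F|$ can attain its supremum only for a flat measure. Across the regular set $F$ continues harmonically after a change of sign, and this lets us produce a maximum point by rescaling.

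\subsection{An attained maximum}
\begin{lemma}\label{lem:half}
Let $\mu\in\cM$ and let $\nu$ be a unit vector. Suppose that $0\in\Gamma\subset\{x\cdot\nu\le0\}$ and that $F\equiv v\ne0$ on $\{x\cdot\nu>0\}$. Then $\mu=|v|\cH^n|_{\nu^\perp}$ and $v=|v|\nu$.
\end{lemma}

\begin{proof}
For $t>1$,
\[
 \nu\cdot(F(0,1)-F(0,t))=\int|y\cdot\nu|\,(p_1(y)-p_t(y))\,d\mu(y).
\]
The left side is bounded, so $\int|y\cdot\nu|\,p_1(y)\,d\mu(y)<\infty$ by monotone convergence. Hence $R^{-N}\int_{B_R}|y\cdot\nu|\,d\mu\to0$, and every blow-down is supported in $\nu^\perp$. The field of a blow-down equals $v$ on $\{x\cdot\nu>0\}$, so the blow-down is nonzero by Lemma~\ref{lem:compact}(ii). By Lemma~\ref{lem:planar} and Corollary~\ref{cor:down}, $\mu$ is flat. Now use \eqref{eq:flat}.
\end{proof}

\begin{lemma}\label{lem:max}
Let $\mu\in\cM$. If $|F|$ attains a positive maximum $M$ on $\R^d\setminus\Gamma$, then $\mu$ is flat with density $M$.
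\end{lemma}

\begin{proof}
By the strong maximum principle, $F\equiv v$ on a component $W$ of $\R^d\setminus\Gamma$, with $|v|=M$. Let $x\in W$, let $y\in\Gamma$ be a nearest point, and put $\nu=(x-y)/|x-y|$. A limit of $\mu_{y,r}$ as $r\to0$ is supported in $\{\xi\cdot\nu\le0\}$, and its field is $v$ on the complementary half-space. Its support contains $0$ by Lemma~\ref{lem:compact}(ii). So $\nu=v/M$ by Lemma~\ref{lem:half}.

It follows that $\dist(\cdot,\Gamma)$ has gradient $v/M$ almost everywhere in $W$. It is therefore affine on $W$, and it vanishes on $\partial W$. Hence $W$ is a half-space, and Lemma~\ref{lem:half} applies.
\end{proof}

\subsection{Proof of the classification}
\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $\mu\in\cM$, and let $M$ be the supremum of $|F|$ on $\R^d\setminus\Gamma$, with $M=0$ if this set is empty. We have $\Theta(\cdot,t)\to0$ in $L^1_{\rm loc}(\R^d)$ as $t\to0$. If $M=0$, then Lemma~\ref{lem:collapse} gives $F(\cdot,t)\to0$ in $L^1_{\rm loc}(\R^d)$. This is impossible, because $\dv_xF(\cdot,t)$ tends to a positive multiple of $\mu$. Thus $0<M<\infty$.

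Any limit $\mu'$ of rescalings of $\mu$ satisfies $|F'|\le M$ off $\Gamma'$. Indeed, if $x\notin\Gamma'$ and $F'(x)\ne0$, then the rescaled supports stay away from $x$ by Lemma~\ref{lem:compact}(ii), and part (i) of that lemma applies.

Choose $x_k\notin\Gamma$ with $|F(x_k)|\to M$, and let $y_k\in\Gamma$ be nearest to $x_k$. The field of a limit of $\mu_{y_k,|x_k-y_k|}$ has modulus $M$ at a point off the support. The limit measure is nonzero by Lemma~\ref{lem:compact}(ii), so it is flat with density $M$ by Lemma~\ref{lem:max}. By Lemma~\ref{lem:soft}(i) and Proposition~\ref{prop:reg}, along a subsequence $y_k\in\Reg\mu$ and $\theta(y_k)\to M$.

Suppose that $\mu$ is not flat. Lemma~\ref{lem:pick} gives a non-flat $\mu'\in\cM$ with $|F'|\le M$, for which $0$ is regular with density $M$. Near $0$, the Lipschitz graph $\Gamma'$ has two sides $W^\pm$. Let $\nu(y)$ be the unit normal to $P_y$ that points into $W^+$. We claim that
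\begin{equation}\label{eq:jump}
 F'(x)\to\pm\theta(y)\nu(y)\qquad\text{as }W^\pm\ni x\to y\in\Gamma'.
\end{equation}
Let $W^\pm\ni x_j\to y$, let $y_j\in\Gamma'$ be nearest to $x_j$, and put $r_j=|x_j-y_j|$. By \eqref{eq:edecay}, \eqref{eq:tdecay} and Lemma~\ref{lem:soft}(ii), $\mu'_{y_j,r_j}\to\theta(y)\cH^n|_{P_y}$. Every limit of the unit vectors $(x_j-y_j)/r_j$ is at distance one from $P_y$. As the graph has slope at most $1/50$, these vectors tend to $\pm\nu(y)$. Now \eqref{eq:jump} follows from Lemma~\ref{lem:compact}(i) and \eqref{eq:flat}.

Define $V=\pm F'$ on $W^\pm$. By \eqref{eq:jump}, $V$ extends continuously across $\Gamma'$, and $|V(0)|=M$. It is divergence-free and curl-free on both sides of the graph. Integrating by parts on each side, we see that the same holds in distributions near $0$. Thus $V$ is harmonic, and $|V|\equiv M$ near $0$ by the maximum principle. By Lemma~\ref{lem:max}, $\mu'$ is flat, a contradiction.
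\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinity}]
Here $d>n$ is arbitrary. The given blow-down belongs to $\cM$. It is also reflectionless as a measure on the $(n+1)$-plane that carries it. So it is flat by Theorem~\ref{thm:one}, and $\mu$ is flat by Corollary~\ref{cor:down}.

Under \eqref{eq:energy}, choose $R_k\to\infty$ with $\mu(B_{R_k})\ge cR_k^n$ such that $\mu_{0,R_k}$ converges. The limit is nonzero. The orthogonal energy of $\mu_{0,R_k}$ on $B_\rho$ equals $R_k^{-n-1}\mathcal E_P(\rho R_k)$, which tends to zero. By lower semicontinuity the limit has zero orthogonal energy, so it is supported in a translate of $P$.
\end{proof}

\section{Proof of Theorem~\ref{thm:manifold}: Morse theory for the potential}\label{sec:morse}
This section studies the function $u(x,t)/t$ on $\HH$. Above a regular point of nearly maximal density we construct an $m$-dimensional disc on which a perturbation of this function exceeds the maximal density. Formula \eqref{eq:trace} restricts the critical points that can obstruct raising the disc further. We conclude that the boundary of the disc cannot link the support.

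Homology and cohomology have coefficients in $\mathbb Z/2$. Let $\Sigma\subset\Gamma$ be closed and $x\in\Sigma\cap\Reg\mu$. The discs $x+\{\nu\in P_x^\perp:|\nu|\le\rho\}$ that meet $\Gamma$ only at $x$ all define the same class
\[
 [x]\in H_m(\R^d,\R^d\setminus\Sigma).
\]

\subsection{A linking criterion}
\begin{proposition}\label{prop:link}
Let $\mu\in\cM$, and let $\Sigma\subset\Gamma$ be a closed set containing a regular point. Suppose that $u(\cdot,0)$ is constant on $\Sigma$, and that $[x]\ne0$ for every $x\in\Sigma\cap\Reg\mu$. Then $\mu$ is flat.
\end{proposition}

\begin{proof}
Suppose that $\mu$ is not flat. Let $\theta_*$ be the supremum of $\theta$ on $\Sigma\cap\Reg\mu$, and apply Lemma~\ref{lem:pick} to a maximizing sequence $y_k$. Put $\mu_k=\mu_{y_k,r_k}\to\mu'$. Normalize the potential $u_k$ to vanish on the rescaled set $\Sigma_k$. Below, $E$ always denotes an $(n+1)$-dimensional subspace of $\R^{d+1}$.

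\emph{Step 1: a barrier.} By Theorem~\ref{thm:one}, neither $\Gamma$ nor $\Gamma'$ lies in an $(n+1)$-plane. By \eqref{eq:trace}, $\tr_E\nabla^2u_k>0$ on $\HH$. By vague convergence and compactness of the family of planes $z+E$, there is $c_0>0$ such that, for large $k$,
\[
 \tr_E\nabla^2u_k(z)\ge c_0\qquad(z\in\HH,\ |z|\le2).
\]
Let $\alpha=\beta/2$. Take a smooth $\chi\ge0$ supported in $\{|z|<2\}$ and equal to one for $|z|\le1$. The Hessian of $t^{1+\alpha}\chi$ is bounded below on $\HH$. Hence there is $\eta>0$, independent of $k$, such that
\begin{equation}\label{eq:strict}
 U_k=u_k+\eta t^{1+\alpha}\chi\quad\text{satisfies}\quad
 \tr_E\nabla^2U_k>0\ \text{ on }\HH\text{ for all }E.
\end{equation}
Let $C_1$ bound $|\nabla U_k|$ for all $k$, and put $\Lambda=C_1+2$ and $T=2(\Lambda+1)/\theta_*$.

\emph{Step 2: the initial disc.} Let $P_0$ and $\theta_k$ be the tangent plane and density of $\mu_k$ at $0$. Take $\nu\perp P_0$ with $|\nu|\le Tt$, and suppose that $\rho=(|\nu|^2+t^2)^{1/2}\le1$. For $y\in\R^d$,
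\[
 |(\nu,t)-y|^2=|(0,\rho)-y|^2-2\nu\cdot y.
\]
The kernel of the potential is a function of the squared distance. Expand it to second order in that variable, and use $|\nu\cdot y|\le|\nu|\dist(y,P_0)$. With \eqref{eq:tails} and \eqref{eq:edecay} this gives
\[
 |u_k(\nu,t)-u_k(0,\rho)-\nu\cdot F_k(0,\rho)|
 \le C_Tt^2\int\frac{\dist(y,P_0)^2}{(t+|y|)^{n+3}}\,d\mu_k(y)\le Ct^{5/4}.
\]
By \eqref{eq:tdecay}, $|F_k(0,\rho)|\le C\rho^\beta$ and $u_k(0,\rho)=\int_0^\rho\Theta_k(0,s)\,ds=\theta_k\rho+O(\rho^{1+\beta})$. Therefore
\[
 U_k(\nu,t)/t\ge\theta_k\rho/t+\eta t^\alpha-C_2t^\beta,
\]
with $C_2$ independent of $k$.

Fix $t_0<1/(10(T+1))$ so that $4\delta:=\eta t_0^\alpha-C_2t_0^\beta>0$. Then fix a large $k$ with $\theta_k>\max\{\theta_*-\delta,\theta_*/2\}$, and drop the index $k$. The disc $D_0=\{(\nu,t_0):\nu\perp P_0,\ |\nu|\le Tt_0\}$ satisfies
\begin{equation}\label{eq:disc}
 U/t\ge\theta_*+3\delta\ \text{ on }D_0,\qquad U/t\ge\Lambda+1\ \text{ on }\partial D_0.
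\end{equation}
Let $\pi(x,t)=x$. By Proposition~\ref{prop:reg}, $\pi D_0$ represents the nonzero class $[0]$. Evaluating \eqref{eq:disc} at the center also shows that $\theta_*+3\delta\le C_1$.

\emph{Step 3: a Morse function.} The function $q(z)=\log((1+|z|^2)/t)\ge\log2$ is proper on $\HH$, and $t|\nabla q|+t^2|\nabla^2q|\le C$. For small $\sigma>0$ consider
\[
 f=U/t+\psi,\qquad\psi=-\sigma q.
\]
Since $t\partial_tf=\partial_tU-U/t+O(\sigma)$, we have $t\partial_tf\le-1/2$ wherever $U/t\ge\Lambda-1$. On $\{f\ge\theta_*\}$ the latter condition holds outside a compact set. So the critical points in $\{f\ge\theta_*\}$ lie in a compact set and satisfy $U/t<\Lambda-1$. Outside a compact set, the gradient of $f$ on $\{f\ge\theta_*\}$ has length at least $1/2$ in the complete metric $t^{-2}|dz|^2$.

Add to $\psi$ a small compactly supported function, so that the critical points in $\{f\ge\theta_*+\delta\}$ become nondegenerate, with distinct values. This can be done while keeping the preceding properties, and so that
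\begin{equation}\label{eq:psi}
 -2\sigma q\le\psi\le0,\qquad t|\nabla\psi|+t^2|\nabla^2\psi|\le C\sigma.
\end{equation}

Write $X_c=\{f\ge c\}$, and fix a regular value $\lambda\in(\theta_*+\delta,\theta_*+2\delta)$. If $x\in\Sigma$, then $U(x,t)\le C_1t$, so $(x,t)\notin X_\Lambda$. Thus $\pi$ induces a map
\[
 \pi_*:H_m(X_\lambda,X_\Lambda)\longrightarrow H_m(\R^d,\R^d\setminus\Sigma).
\]
By \eqref{eq:disc}, $\pi_*\ne0$ for small $\sigma$. We shall show that $\pi_*=0$.

\emph{Step 4: the critical points.} We claim that the following holds for small $\sigma$. Let $p$ be a critical point with $f(p)\ge\theta_*+\delta$, at which $\nabla^2f$ has exactly $m$ positive eigenvalues. Then there is a flat $m$-disc $D_p\subset\HH$ centered at $p$ such that
\begin{equation}\label{eq:Dp}
 \nabla^2(f|_{D_p})>0,\qquad\partial D_p\subset X_\Lambda,\qquad\pi D_p\cap\Sigma=\varnothing.
\end{equation}

Suppose that the claim fails for $\sigma_j\to0$ and critical points $p_j=(x_j,t_j)$ of the corresponding functions $f_j$. At $p_j$ we have $\nabla^2(tf_j)=t\nabla^2f_j$, and this matrix has $d+1-m=n+1$ negative eigenvalues. Put $h_j=U(p_j)/t_j\in[\theta_*+\delta,\Lambda]$. By \eqref{eq:psi} there are subspaces $E_j$ with
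\begin{equation}\label{eq:crit}
 \nabla U(p_j)=(0,h_j)+O(\sigma_j),\qquad t_j\tr_{E_j}\nabla^2U(p_j)\le C\sigma_j.
\end{equation}
By \eqref{eq:strict}, the points $p_j$ leave every compact subset of $\HH$. Hence the rescalings $t_j^{-1}(U-u)(x_j+t_jx,t_jt)$ of the barrier tend to zero in $C^2_{\rm loc}(\HH)$.

Pass to a subsequence along which $h_j\to h$, $E_j\to E$ and $\mu_{x_j,t_j}\to\widetilde\mu$, with $t_j^{-1}u(x_j+t_jx,t_jt)\to\widetilde u$. At the point $z_0=(0,1)$, \eqref{eq:crit} gives
\[
 \widetilde u(z_0)=h,\qquad\nabla\widetilde u(z_0)=(0,h),\qquad\tr_E\nabla^2\widetilde u(z_0)\le0.
\]
By \eqref{eq:trace}, $\widetilde\mu$ is supported in $(z_0+E)\cap\R^d$, which has dimension at most $n$. It is nonzero because $h>0$, so it is flat by Lemma~\ref{lem:planar}. Comparing with \eqref{eq:flat}, we find a linear subspace $P$ such that
\[
 \widetilde\mu=h\cH^n|_P,\qquad\widetilde u(x,t)=h(\dist(x,P)^2+t^2)^{1/2},\qquad h\ge\theta_*+\delta.
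\]

Let $D_j=\{(x_j+t_j\nu,t_j):\nu\perp P,\ |\nu|\le T\}$. By \eqref{eq:psi},
\[
 f_j(x_j+t_j\nu,t_j)-f_j(p_j)\longrightarrow h\bigl((1+|\nu|^2)^{1/2}-1\bigr)\quad\text{in }C^2(\{|\nu|\le T\}).
\]
So $f_j|_{D_j}$ has positive definite Hessian for large $j$, and $f_j\ge\theta_*T-o(1)>\Lambda$ on $\partial D_j$.

It follows that $\pi D_j$ must contain a point $x_j'\in\Sigma$ for large $j$. By Lemma~\ref{lem:soft}(i), $\mu_{x_j',t_j}\to h\cH^n|_P$. By Proposition~\ref{prop:reg}, $x_j'$ is regular and $\theta(x_j')\to h>\theta_*$. This contradicts the definition of $\theta_*$, and proves the claim.

\emph{Step 5: conclusion.} By Step 3, $f$ satisfies the Palais--Smale condition on $\{\lambda\le f\le\Lambda\}$ in a complete metric. It has finitely many critical points there, so Morse theory applies \cite{Palais}. Let $p$ be one of them, with value $c$. For small $\eps>0$, the group $H_m(X_{c-\eps},X_{c+\eps})$ vanishes unless $\nabla^2f(p)$ has exactly $m$ positive eigenvalues. In that case it is generated by $D_p$, since $f|_{D_p}$ is convex with a nondegenerate minimum at $p$. Apply the exact sequence
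\[
 H_m(X_{c+\eps},X_\Lambda)\to H_m(X_{c-\eps},X_\Lambda)\to H_m(X_{c-\eps},X_{c+\eps})
\]
at the critical values in decreasing order. It shows that the discs $D_p$ generate $H_m(X_\lambda,X_\Lambda)$. By \eqref{eq:Dp}, $\pi_*$ vanishes on each of them. This contradicts Step 3.
\end{proof}

\subsection{Verification of the hypotheses}
\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
We first show that $u(\cdot,0)$ is constant on every connected Lipschitz $n$-manifold $S\subset\Gamma$. By \eqref{eq:growth}, $\mu|_S=\vartheta\cH^n|_S$ with $\vartheta$ bounded. By the standard density theorems for rectifiable sets \cite{Mattila},
\begin{equation}\label{eq:tangent}
 \mu_{x,r}\to\vartheta(x)\cH^n|_{T_xS}\quad(r\to0)\qquad\text{for $\cH^n$-almost every }x\in S.
\end{equation}
At such a point, the uniformly Lipschitz functions $r^{-1}(u(x+ry,rt)-u(x,0))$ converge to $\vartheta(x)(\dist(y,T_xS)^2+t^2)^{1/2}$. This is \eqref{eq:flat} if $\vartheta(x)>0$, and follows from Lemma~\ref{lem:compact}(ii) if $\vartheta(x)=0$. So in bi-Lipschitz charts $u|_S$ has derivative zero almost everywhere, and it is constant.

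Next recall Alexander duality \cite[Chapter~VIII]{Dold}: for closed $\Sigma\subset\R^d$,
\[
 H_m(\R^d,\R^d\setminus\Sigma)\cong\check H^n_c(\Sigma).
\]
Suppose that $S$ is a connected $n-$manifold, open in $\Sigma$, which coincides with $\Gamma$ near a regular point $x$. Then $[x]$ corresponds to the image of the nonzero element of $H^n_c(S)\cong\mathbb Z/2$ in $\check H^n_c(\Sigma)$.

(a) Passing to a component, assume that $\Sigma$ is connected. The potential is constant on $\Sigma$. Since $\mu(\Sigma)>0$, \eqref{eq:tangent} shows that $\Sigma$ contains a regular point. Near any $x\in\Sigma\cap\Reg\mu$, the manifolds $\Sigma$ and $\Gamma$ coincide, by invariance of domain. Taking $S=\Sigma$ gives $[x]\ne0$, and Proposition~\ref{prop:link} applies.

(b) By \eqref{eq:growth}, $\mu(\Sing\mu)=0$, so $\Reg\mu\ne\varnothing$. Let $S$ be a component of $\Reg\mu$ and $\Sigma=\overline S$. The potential is constant on $\Sigma$, and $\Sigma\cap\Reg\mu=S$. The closed set $Z=\Sigma\setminus S$ is $\cH^{n-1}$-null. By Szpilrajn's theorem it has topological dimension at most $n-2$ \cite[Chapter~VII]{HW}, so $\check H^{n-1}_c(Z)=0$. The exact sequence
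\[
 \check H_c^{n-1}(Z)\to H_c^n(S)\to\check H_c^n(\Sigma)
\]
shows that $[x]\ne0$ for all $x\in S$. Proposition~\ref{prop:link} applies again.
\end{proof}

\end{document}
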